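\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{defis}[thm]{Definitions}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corE}{Corollary E}

\newcommand{\Ga}{\Gamma}
\newcommand{\Th}{\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Mk}{\operatorname{Mk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tmin}{\otimes_{\min}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Quasi-Specker compactifications and solid non-exact groups}
\author{Claude}
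\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}

We construct a finitely generated group which is not exact and whose von Neumann algebra is a solid $\mathrm{II}_1$ factor. In particular, solidity of a group factor does not imply bi-exactness of the group. The group has a quasi-Specker compactification whose boundary consists of means. The construction of this boundary gives property (S) and the Akemann--Ostrand property, so neither of them implies exactness. Ozawa's proof of solidity also requires local reflexivity of the reduced $C^*$-algebra. We replace it by a decomposition of measures on the group into an amenable part and a part which is bounded in a non-commutative $L^4$ norm.

\section{Introduction}

A \emph{quasi-Specker compactification} of a discrete group $\Ga$ is a compact Hausdorff space in which $\Ga$ is open and dense, to which left and right translations extend continuously, and whose boundary is fixed pointwise by the right translations. H.~Abels \cite{Ab} classified those with totally disconnected boundary by means of almost invariant sets. C.~Toromanoff \cite{To} showed that every convergence action on at least three points gives such a compactification, and obtained a converse for totally disconnected boundaries from the geometry of the Cayley graph. In his paper, as in ours, a boundary at which far translates of a bounded set collapse to a point is built and studied without any assumption of hyperbolicity or amenability.

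In operator algebras the same compactifications are said to be \emph{small at infinity}, and they are normally used together with amenability of the boundary action. Let us recall the notions involved. We write $\lambda,\rho$ for the left and right regular representations, $C^*_\lambda,C^*_\rho$ for the $C^*$-algebras they generate, and $L(\Ga)$ for the group von Neumann algebra.
\begin{itemize}
\item The group $\Ga$ has \emph{property (S)} if there is a map $\eta:\Ga\to\Prob(\Ga)$ such that $\|\eta(gxh)-g\,\eta(x)\|_1\to0$ as $x\to\infty$, for all $g,h\in\Ga$. It is \emph{bi-exact} if it is exact and has property (S), see \cite[Chapter 15]{BO} and \cite{BDV}.
\item It has the \emph{Akemann--Ostrand property} (AO) if $a\otimes b\mapsto ab$ defines a continuous map from $C^*_\lambda\tmin C^*_\rho$ to the Calkin algebra of $\ell^2\Ga$ \cite{AO}.
\item A finite von Neumann algebra is \emph{solid} if the relative commutant of every diffuse von Neumann subalgebra is injective.
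\end{itemize}

N.~Ozawa \cite{OzS} proved that $L(\Ga)$ is solid when $\Ga$ is exact and has (AO), in particular when $\Ga$ is bi-exact. This leaves the question of the converse: must a group be bi-exact, or at least exact, if its von Neumann algebra is solid? A related question is whether (S) or (AO) already forces exactness (see \cite{De} for the case of (S)).

Several results come close. J.~Peterson \cite{Pe} obtains solidity from a proper cocycle into a multiple of $\lambda$ without assuming exactness, but we know of no non-exact group with such a cocycle. The extension to arrays by I.~Chifan and T.~Sinclair \cite{CS} assumes exactness. C.~Ding and J.~Peterson \cite{DP} define bi-exactness for von Neumann algebras and find solid algebras without this property; their examples come from Gaussian and $q$-Gaussian constructions rather than from groups. K.~Oyakawa \cite{Oy} proves that finitely generated classical $C'(1/33)$ groups are bi-exact.

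\medskip

We answer both questions in the negative. Let us fix a sequence $(\Th_n)$ of finite connected simple regular graphs of the same degree $\Delta\ge3$, whose girth tends to infinity and whose diameter is bounded by a constant multiple of the girth. The expanders of \cite{LPS} are an example.

\begin{thmA}[Theorem \ref{S}]
There is a finitely generated torsion-free group $\Ga$ with property (S) whose Cayley graph contains isometric copies of infinitely many of the $\Th_n$. It has a quasi-Specker compactification whose boundary is an invariant compact set of means on $\Ga$.
\end{thmA}

The group $\Ga$ is a graphical small cancellation group of the kind introduced by M.~Gromov \cite{Gro} and D.~Osajda \cite{Os}, with one more condition on the labelling. All the statements below concern this group.

\begin{corB}[Proposition \ref{AO}]
The group $\Ga$ has (S) and (AO) and is not exact.
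\end{corB}

Solidity does not follow formally. In \cite{OzS}, local reflexivity, which is a consequence of exactness, is needed to pass from the reduced $C^*$-algebra to the von Neumann algebra. The main step of this paper is to make this passage without exactness.

\begin{thmC}[Theorem \ref{LR}]
Let $M=\rho(\Ga)''$ and let $D$ be a unital $C^*$-algebra. If a representation of the algebraic tensor product $M\odot D$ is normal on $M$ and is continuous for the minimal norm on $C^*_\rho\odot D$, then it is continuous for the minimal norm on $M\odot D$.
\end{thmC}

Together with Corollary B, this gives:

\begin{thmD}[Theorem \ref{solid}]
The algebra $M\cong L(\Ga)$ is a solid $\mathrm{II}_1$ factor. Moreover, for every free ultrafilter $\omega$ on $\mathbb N$, the bimodule $L^2(M^\omega)\ominus L^2(M)$ is weakly contained in the coarse bimodule.
\end{thmD}

The second assertion is the property established for free group factors in \cite{OzC}. A group is exact if and only if its von Neumann algebra is weakly exact \cite{OzW}. Choosing expanders for the $\Th_n$, we therefore obtain:

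\begin{corE}
There is a finitely generated group which does not coarsely embed into Hilbert space and whose von Neumann algebra is a solid $\mathrm{II}_1$ factor. This factor is not weakly exact.
\end{corE}

Some of our tools are borrowed. The use of the local lemma to label graphs is due to Osajda \cite{Os}, and our additional condition is modelled on a theorem of J.~Beck on words \cite{Be}. Lemma \ref{av} is a form of the averaging argument used for hyperbolic groups in \cite[Section 5.3]{BO}. Weighting the relators met by a geodesic is close in spirit to \cite{Oy}. Partitioning a space according to ratios of volumes of balls is familiar from metric embedding theory \cite{KLMN}. The deduction of solidity from Theorem C follows \cite{OzS,OzC}.

\subsubsection*{Structure of the paper}

Section \ref{s2} collects notation and standard facts. The group is defined in section \ref{s3}, and section \ref{s4} compares geodesics with nearby endpoints. Theorem A and Corollary B are proved in section \ref{s5}. Section \ref{s6} contains the decomposition of measures, from which we deduce Theorems C and D in section \ref{s7}.

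\section{Preliminaries}\label{s2}

We write $d$ for graph distances, $B(x,r)$ for closed balls, $|u|$ for the word length of a group element and $|\gamma|$ for the number of edges of a path. If $F$ is a non-zero non-negative summable function, we put $[F]=F/\|F\|_1$. The triangle inequality gives
\begin{equation}\label{norm}
\|[F]-[H]\|_1\le \frac{2\|F-H\|_1}{\max(\|F\|_1,\|H\|_1)}.
\end{equation}

\begin{lem}\label{av}
Let $(f^k)_{k\ge0}$ and $(h^k)_{k\ge0}$ be non-decreasing sequences of non-zero non-negative summable functions on a set, with $f^k\le h^{k+1}$ and $h^k\le f^{k+1}$. Let $K,K'\ge1$ be integers with $|K-K'|\le1$, and assume that $\|f^{K+1}\|_1\le c\|f^0\|_1$ and $\|h^{K'+1}\|_1\le c\|h^0\|_1$. Then $F=\sum_{k<K}f^k$ and $H=\sum_{k<K'}h^k$ satisfy
$$\|[F]-[H]\|_1\le 8c/\min(K,K').$$
\end{lem}

\begin{proof}
We have $F-H\le 2h^{K'+1}$ and $H-F\le 2f^{K+1}$. Hence $\|F-H\|_1\le 2c(\|F\|_1/K+\|H\|_1/K')$, and \eqref{norm} applies.
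\end{proof}

For a finitely supported function $f$ on a group $\Ga$, let $\|f\|_4$ be the \textbf{non-commutative $L^4$ norm} of $\sum_x f(x)\lambda_x$ with respect to the canonical trace. When $f\ge0$,
\begin{equation}\label{L4}
\|f\|_4^4=\sum_{u\in\Ga}\Big(\sum_{x\in\Ga} f(x)f(xu)\Big)^2 .
\end{equation}
This norm is invariant under left and right translations, and it is monotone on non-negative functions.

Representations are unital, and \textbf{min-continuous} means continuous for the minimal tensor norm. We will use the following facts, see \cite{Co,EL,BO}.
\begin{itemize}
\item[(I1)] The commutant of an abelian von Neumann algebra is injective. Injectivity passes to commutants and to ranges of conditional expectations.
\item[(I2)] If $N$ is injective, the product map on $N\odot N'$ is min-continuous.
\item[(I3)] A von Neumann algebra $Q$ with a faithful normal tracial state $\tau$ is injective if the functional $a\otimes b^{\mathrm{op}}\mapsto\tau(ab)$ is min-continuous on $Q\odot Q^{\mathrm{op}}$.
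\end{itemize}

\section{Labelled graphs}\label{s3}

In this section we label the graphs $\Th_n$ in such a way that two occurrences of a word are always far apart, and we define $\Ga$.

\medskip

Let $g_n$ be the girth of $\Th_n$, and choose an integer $A\ge1$ with $\operatorname{diam}\Th_n\le Ag_n$. After passing to a subsequence, $g_n\ge200$ and the integers $m_n=\lfloor g_n/100\rfloor$ are strictly increasing. Put $C=200A$, so that $\operatorname{diam}\Th_n\le Cm_n$. An \textbf{$m$-string} is the sequence of vertices of a simple path with $m$ vertices.

\begin{lem}\label{col}
The vertices of $\bigsqcup\Th_n$ have a colouring with finitely many colours such that:
\begin{itemize}
\item[(a)] two $m$-strings $(v_i)$, $(v'_i)$ of the same $\Th_n$, with $v_i\ne v_i'$ for all $i$ and $d(v_1,v'_1)\le Cm$, have different colour sequences;
\item[(b)] if $n'<n$, an $m_{n'}$-string of $\Th_n$ and an $m_{n'}$-string of $\Th_{n'}$ have different colour sequences.
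\end{itemize}
\end{lem}

\begin{proof}
Suppose that the graphs before $\Th_n$ are coloured with $q$ colours, and colour the vertices of $\Th_n$ independently and uniformly. For each pair of $m$-strings as in (a) or (b), consider the event, said to have size $m$, that their colour sequences agree. It involves at most $2m$ vertices of $\Th_n$.

Its probability is at most $q^{-m/2}$. This is clear for (b). For (a), the pairs $\{v_i,v'_i\}$ form a graph with at least $m$ vertices, none of them isolated, and the colouring has to be constant on its components.

A vertex is involved in at most $3m\Delta^{(C+2)m+1}\le b^m$ events of size $m$, where $b$ depends only on $\Delta$ and $C$. Give an event of size $m$ the weight $(4b)^{-m}$. The events involving one vertex have total weight at most $1/3$. So the product of the numbers $1-\text{weight}$, over all events sharing a vertex with a given event of size $m$, is at least $4^{-m}$. For $q=(16b)^2$ we have $q^{-m/2}\le(4b)^{-m}4^{-m}$, which is the hypothesis of the local lemma \cite[Lemma 5.1.1]{AS}. Thus all the events can be avoided, with $q$ independent of $n$.
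\end{proof}

By (a) with $m=1$, distinct vertices at distance at most $2$ have different colours. Label an oriented edge by the ordered pair of the colours of its ends. Let $S$ be the set of labels, with $(i,j)^{-1}=(j,i)$. Distinct edges issuing from a vertex have distinct labels. Hence two distinct paths with the same label differ at every position, and Lemma \ref{col} gives:
\begin{itemize}
\item[(L1)] Two distinct simple paths of length $k\ge1$ in $\Th_n$ with the same label have origins at distance greater than $Ck$.
\item[(L2)] Call \textbf{piece} a non-backtracking path whose label is also the label of another path in $\bigsqcup\Th_n$. Every piece in $\Th_n$ has length less than $g_n/100$.
\end{itemize}
For (L2), if the other path lies in $\Th_{n'}$, apply (a) or (b) to the first $\min(m_n,m_{n'})$ vertices of the two paths.

\begin{defis}\
\begin{itemize}
\item The group $\Ga$ is generated by $S$, and its relators are the labels of the closed paths in the graphs $\Th_n$. Its Cayley graph, with edges from $x$ to $xs$, is denoted by $Y$.
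\item A \textbf{cell} is the image $\Th$ of some $\Th_n$ under a label-preserving map to $Y$. We put $g(\Th)=g_n$.
\end{itemize}
\end{defis}

Property (L2) is the graphical $C'(1/100)$ condition. Graphical small cancellation theory (\cite{Ol,Gru}, and \cite[Theorem 1.23 and Lemma 2.15]{GS}) provides the following facts.
\begin{itemize}
\item[(G1)] The group $\Ga$ is torsion-free. Every label-preserving map $\Th_n\to Y$ is an isometric embedding with convex image.
\item[(G2)] Every closed path in $Y$ bounds a van Kampen diagram whose faces are labelled by simple cycles of the $\Th_n$ and whose interior arcs are pieces.
\end{itemize}
In particular a geodesic meets a cell in a subpath, and each face of such a diagram is mapped into a cell. By (L2),
\begin{equation}\label{piece}
\text{a geodesic lying in two cells $\Th\ne\Th'$ has length less than } \min(g(\Th),g(\Th'))/100 .
\end{equation}

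\section{Markers of a geodesic}\label{s4}

Two geodesics with nearby endpoints may cross a cell along unrelated routes. We attach to a geodesic a set of edges and cells which is insensitive to this.

\begin{defis}
Let $\gamma$ be a finite geodesic in $Y$.
\begin{itemize}
\item A cell $\Th$ is \textbf{large} for $\gamma$ if $|\gamma\cap\Th|\ge g(\Th)/4$, and \textbf{visible} for $\gamma$ if $|\gamma\cap\Th|\ge g(\Th)/8$.
\item A \textbf{marker} is an edge or a cell of $Y$. The set $\Mk(\gamma)$ consists of the large cells and of the edges of $\gamma$ lying in no large cell. The set $\Mk^+(\gamma)$ consists of the visible cells and of all edges of $\gamma$.
\item Two geodesics are \textbf{$k$-close} if their origins are at distance at most $k$, and so are their terminal points.
\end{itemize}
\end{defis}

Among three subpaths of $\gamma$ with a common edge, one is covered by the two others. So \eqref{piece} implies that
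\begin{equation}\label{two}
\text{each edge of $\gamma$ lies in at most two visible cells.}
\end{equation}

\begin{lem}\label{quad}
Let $\gamma$ and $\gamma'$ be $k$-close. Every edge of $\gamma'$ satisfies one of the following:
\begin{itemize}
\item[(i)] it is an edge of $\gamma$;
\item[(ii)] it lies in a cell which is large for both $\gamma$ and $\gamma'$;
\item[(iii)] it is one of the first $101Ak$ or of the last $101Ak$ edges of $\gamma'$.
\end{itemize}
\end{lem}

\begin{proof}
Join the corresponding endpoints by geodesics $\alpha,\beta$ and fill the resulting quadrangle as in (G2).

We first show that every face has at most $12$ interior arcs, by the usual curvature count \cite{St}. Consider a disc component of the diagram with at least two faces. Since each side of the quadrangle is embedded, the boundary of this disc is made of at most four geodesics. Suppress the vertices of degree $2$. For a face with $e$ exterior and $i$ interior arcs, put $\kappa=6-2e-i$. Euler's formula gives $\sum\kappa\ge6$.

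If $e=0$ then $i>100$. If $e\ge2$ then $i\ge2$. If $e=1$ and the exterior arc is geodesic, then the interior arcs make up at least half of the perimeter, so $i>50$. Hence $\kappa\le0$, except for at most four faces containing a corner, for which $\kappa\le3$. It follows that every face has $\kappa\ge-6$, and so $i\le12$.

Call a cell \emph{negligible} if it meets $\alpha\cup\beta$ and has girth at most $100k$. An edge of $\gamma'$ lying in $\alpha\cup\beta$ or in a negligible cell satisfies (iii).

Now consider a face of perimeter $\ell$ whose cell $\Th$ is not negligible, and put $g=g(\Th)\le\ell$. Let $p$ and $p'$ be the numbers of its edges on the sides $\gamma$ and $\gamma'$. At most $g/50$ of its edges are on $\alpha\cup\beta$ and at most $12g/100$ are interior. Thus $p+p'\ge\ell-0.14g$. As $\gamma$ and $\gamma'$ are geodesics, $p,p'\le\ell/2$. Therefore $p,p'\ge0.36g$, and $\Th$ is large for both. This settles the edges of $\gamma'$ which lie on a face. Any other edge of $\gamma'$ is identified in the diagram with an edge of $\gamma$, $\alpha$ or $\beta$.
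\end{proof}

\begin{lem}\label{entry}
Let $\gamma$ be a geodesic with origin $x$. If a cell $\Th$ meets both $\gamma$ and $B(x,t)$, then $\gamma$ reaches $\Th$ after at most $202At$ edges.
\end{lem}

\begin{proof}
Let $\gamma'$ be the part of $\gamma$ from $x$ to its first vertex $y$ in $\Th$. Let $\gamma''\subseteq\Th$ be a geodesic from a point of $B(x,t)$ to $y$. By \eqref{piece}, no cell other than $\Th$ is large for $\gamma''$. Since $\gamma'$ has no edge in $\Th$, only case (iii) can occur in Lemma \ref{quad} for $\gamma''$ and $\gamma'$.
\end{proof}

\begin{prp}\label{stab}
For every $k$ there is $r(k)$ with the following property. If $\gamma$ and $\gamma'$ are $k$-close, every element of $\Mk(\gamma')\setminus\Mk^+(\gamma)$ is contained in the ball of radius $r(k)$ about an endpoint of $\gamma$.
\end{prp}

\begin{proof}
For edges this is Lemma \ref{quad}. Let $\Th$ be a cell of girth $g$ which is large for $\gamma'$ and not visible for $\gamma$, and put $I=\gamma'\cap\Th$. Fewer than $g/8$ edges of $I$ satisfy (i).

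Let $\Th'$ be large for both geodesics. Then $\Th'\ne\Th$, so by \eqref{piece} the path $\gamma'\cap\Th'$ is not contained in $I$, and it meets $I$ in an initial or terminal segment of length less than $g/100$. Hence at most $g/50$ edges of $I$ satisfy (ii).

Since $|I|\ge g/4$, more than $g/10$ of its edges satisfy (iii). So $g\le2020Ak$, and $\Th$ passes within $101Ak$ of an endpoint of $\gamma'$. We conclude with $\operatorname{diam}\Th\le Ag$.
\end{proof}

\section{A boundary of means}\label{s5}

Averaging markers produces a probability measure which hardly depends on bounded changes of the endpoints. This gives Theorem A.

\begin{thm}\label{S}
The group $\Ga$ has property (S), and it has a quasi-Specker compactification whose boundary is equivariantly homeomorphic to a compact set of means on $\Ga$.
\end{thm}

\begin{proof}
Give an edge the weight $1$ and a cell $\Th$ the weight $g(\Th)$. For $x\ne y$ in $\Ga$, let $f^k_{x,y}$ be the weight function restricted to the union of the sets $\Mk(\gamma')$, where $\gamma'$ ranges over the geodesics from $B(x,k)$ to $B(y,k)$.

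Let $\gamma$ be a geodesic from $x$ to $y$. Its markers cover it, and a cell $\Th$ contains at most $Ag(\Th)$ of its edges. By \eqref{two}, the total weight of $\Mk^+(\gamma)$ is at most $17|\gamma|$. With Proposition \ref{stab} we get
$$\|f^0_{x,y}\|_1\ge d(x,y)/A,\qquad \|f^k_{x,y}\|_1\le17\,d(x,y)+E(k),$$
where $E(k)$ is twice the total weight of the markers contained in $B(1,r(k))$.

Choose a non-decreasing sequence of positive integers $K(t)\to\infty$, with increments at most $1$, such that $E(K(t)+1)\le t$ for large $t$. In the measure $\big[\sum_{k<K(d(x,y))}f^k_{x,y}\big]$, replace each marker by the uniform probability on its vertices. This defines $\eta(x,y)\in\Prob(\Ga)$; we also set $\eta(x,x)=\delta_x$. By construction $\eta(gx,gy)=g\,\eta(x,y)$. By Lemma \ref{av} with $c=18A$, moving $x$ or $y$ to a neighbour changes $\eta(x,y)$ by an amount which tends to $0$ as $d(x,y)\to\infty$. So $\eta(x)=\eta(1,x)$ satisfies
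$$\|\eta(gxh)-g\,\eta(x)\|_1=\|\eta(g^{-1},xh)-\eta(1,x)\|_1\longrightarrow0\qquad(x\to\infty).$$

We obtain the compactification as the closure of a diagonal, like the pullbacks of \cite{To}. Let $X$ be the closure of $\{(x,\eta(x))\mid x\in\Ga\}$ in the product of $\Ga\cup\{\infty\}$ with the weak$^*$ compact space of means. It contains $\Ga$ as a dense open subset, and its other points have the form $(\infty,m)$. If a net $(x_i)$ in $\Ga$ converges to $(\infty,m)$, then $(gx_ih)$ converges to $(\infty,gm)$. So the translations extend as required.
\end{proof}

We deduce Corollary B:

\begin{prp}\label{AO}
The group $\Ga$ has (AO) and is not exact.
\end{prp}

\begin{proof}
The first assertion is a standard consequence of (S), and we recall the argument to show that it needs no exactness. Define an isometry $V:\ell^2\Ga\to\ell^2\Ga\otimes\ell^2\Ga$ by
$$V\delta_x=\sum_y\eta(x)(y)^{1/2}\,\delta_y\otimes\delta_{y^{-1}x}.$$
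The operator $(\lambda_g\otimes\rho_h)V-V\lambda_g\rho_h$ sends the vectors $\delta_x$ to pairwise orthogonal vectors, of squared norm at most $\|g\,\eta(x)-\eta(gxh^{-1})\|_1$. It is therefore compact. Hence $V^*(a\otimes b)V-ab$ is compact for all $a\in C^*_\lambda$ and $b\in C^*_\rho$, which gives (AO).

The Cayley graph of an exact group has Yu's property A \cite{OzE}. This property passes to subspaces, and it fails for a family of finite $\Delta$-regular graphs with $\Delta\ge3$ and girth tending to infinity \cite{Wi}. By (G1), $\Ga$ is not exact.
\end{proof}

\section{Decomposition of a measure}\label{s6}

Property A asks for probability measures $\eta_x$, supported at bounded distance from $x$, which vary slowly with $x$. They do not exist on $\Ga$. We show that, once a measure $\nu$ is given, they do exist outside a union of well separated sets on which $\sqrt\nu$ has bounded $L^4$ norm (Proposition \ref{dec}).

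\medskip

We begin inside one cell. If the $\nu$-volume of the balls about a point grows slowly at some scale below the girth, the point can be assigned to a ball which is a tree. If it grows fast at every scale, (L1) gives the $L^4$ bound.

\begin{lem}\label{cell}
For all $\eps\in(0,1)$ and $t\ge1$ there are $L_0,R_0$ with the following property. For every cell $\Th$ and every finite measure $\nu$ on its vertices, there are a subset $G\subseteq\Th$ and measures $\eta_x\in\Prob(B(x,R_0))$, $x\in\Th$, such that:
\begin{itemize}
\item $\|\eta_x-\eta_{x'}\|_1\le\eps$ whenever $x\in\Th\setminus G$, $x'\in\Th$ and $d(x,x')\le t$;
\item $\|1_G\sqrt\nu\|_4^2\le L_0\,\nu(\Th)$.
\end{itemize}
\end{lem}

\begin{proof}
If $\nu=0$, take $G=\Th$. Otherwise add to $\nu$ a uniform measure of the same mass and normalize; this only doubles $L_0$. So we assume that $\nu$ is a probability measure of full support. Put $g=g(\Th)$ and $\delta=\eps/(16t)$. Choose a power of two $K_0\ge t$ such that $\sum e^{-\delta K}\le1/2$, the sum being over the powers of two $K\ge K_0$. A \emph{scale} is a power of two $K$ with $K_0\le K\le g/20$.

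For a scale $K$ and $x,y\in\Th$, put
$$w_x(K,y)=\frac{\nu(y)}{\nu(B(y,8K))}\Big(e^{\delta(3K-d(x,y))}-e^{-\delta K}\Big)_+ .$$
This vanishes unless $d(x,y)<4K$. Let $G=\{x\in\Th\mid\|w_x\|_1<1\}$.

\medskip

\emph{The measures $\eta_x$.} If $y\in B(x,4K)$ then $B(y,8K)\supseteq B(x,4K)$. Hence
$$\sum_{y\in B(x,4K)}\frac{\nu(y)}{\nu(B(y,8K))}\le1 .$$
When $x$ is replaced by $x'$ with $d(x,x')\le t$, the number $e^{\delta(3K-d(x,y))}$ decreases by at most $\delta t$ times its value. Therefore
$$\|(w_x-w_{x'})_+\|_1\le\delta t\Big(\|w_x\|_1+\sum_Ke^{-\delta K}\Big)\le\delta t(\|w_x\|_1+1),$$
and the same holds with $x$ and $x'$ exchanged. If $x\notin G$, it follows that $w_{x'}\ne0$, and \eqref{norm} gives $\|[w_x]-[w_{x'}]\|_1\le8\delta t=\eps/2$.

Take an integer $R_0\ge4t/\eps$. Follow a geodesic from $x$ to $y$ and stay at $y$ after reaching it; let $\zeta_{x,y}$ be the average of the Dirac masses at the first $R_0$ positions. Suppose that $w_x(K,y)>0$ and $d(x,x')\le t$. A geodesic from $x$ to $x'$ then lies in $\Th\cap B(y,g/4)$, which is a tree. Along each of its edges the sequence of positions is shifted by one, so $\|\zeta_{x,y}-\zeta_{x',y}\|_1\le2t/R_0\le\eps/2$. The first assertion thus holds with
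$$\eta_x=\sum_{K,y}[w_x](K,y)\,\zeta_{x,y}\quad\text{if }w_x\ne0,\qquad\eta_x=\delta_x\quad\text{otherwise}.$$

\emph{The $L^4$ bound.} Let $x\in G$ and let $K$ be a scale. Keeping in $\|w_x\|_1$ only the terms $(K,y)$ with $y\in B(x,2K)$, we find
\begin{equation}\label{growth}
\frac{\nu(B(x,2K))}{\nu(B(x,10K))}\le\frac1{e^{\delta K}-e^{-\delta K}}\le2e^{-\delta K}.
\end{equation}
For $u\in\Ga$, put $O(u)=\{x\in G\mid xu\in G\}$ and $\varphi(u)=\sum_{x\in O(u)}\sqrt{\nu(x)\nu(xu)}$. By \eqref{L4} we have to bound $\sum_u\varphi(u)^2$.

Let $u\ne1$. By convexity of $\Th$, a geodesic word for $u$ labels a path of $\Th$ from each point of $O(u)$. So, by (L1), distinct points of $O(u)$ are at distance greater than $200A|u|$. If $K$ is a scale and $K\le|u|<2K$, the balls $B(x,10K)$, $x\in O(u)$, are therefore disjoint, and their masses add up to at most $1$. The Cauchy--Schwarz inequality gives
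$$\varphi(u)^2\le\sum_{x\in O(u)}\frac{\nu(x)\,\nu(xu)}{\nu(B(x,10K))}.$$
Summing over $u$ and using \eqref{growth},
$$\sum_{K\le|u|<2K}\varphi(u)^2\le\sum_{x\in G}\nu(x)\frac{\nu(B(x,2K))}{\nu(B(x,10K))}\le2e^{-\delta K}.$$
All the scales together contribute at most $1$.

Any remaining $u$ satisfies $|u|<K_0$ or $|u|>g/20$. In the first case we use $\varphi(u)\le1$. In the second case $200A|u|>\operatorname{diam}\Th$, so $O(u)$ has at most one point, and these elements contribute at most $\sum_{x,y}\nu(x)\nu(y)=1$. Thus $\sum_u\varphi(u)^2\le|B(1,K_0)|+2$.
\end{proof}

The next lemma reduces the whole group to its cells.

\begin{lem}\label{rel}
For every $\eps>0$ there is an integer $R$ with the following property. Given $o\in\Ga$, there are probability measures $\mu_x$ on the set of markers, defined for $d(x,o)\ge R$, such that:
\begin{itemize}
\item every marker in the support of $\mu_x$ meets $B(x,2R)$;
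\item $\|\mu_x-\mu_{x'}\|_1\le\eps$ when $x$ and $x'$ are adjacent;
\item for every $k$ there is $g_*$, independent of $o$, such that the sets $U_\Th=\{x\mid\mu_x(\Th)>0\}$, for the cells with $g(\Th)\ge g_*$, are at mutual distances greater than $k$.
\end{itemize}
\end{lem}

\begin{proof}
Put $c=7000A^2$. Choose integers $K\ge8c/\eps$ and $R\ge\max(K+1,E(K+1))$, with $E$ as in the proof of Theorem \ref{S}. This time give an edge the weight $1$ and a cell $\Th$ the weight $\min(g(\Th),R)$. Consider the markers $m$ for which there is a geodesic $\gamma'$ from $B(x,j)$ to $o$ such that $m\in\Mk(\gamma')$ and $m$ contains one of the first $R$ edges of $\gamma'$. Let $f^j_x$ be the weight function restricted to them. For $j\le K+1$ these markers meet $B(x,2R)$. As before, $\|f^0_x\|_1\ge R/A$.

Fix a geodesic $\gamma$ from $x$ to $o$. At most $3R$ of its edges meet $B(x,2R)$. By Lemma \ref{entry}, a visible cell $\Th$ meeting $B(x,2R)$ contains at least $\min(g(\Th),R)/8$ of the first $405AR$ edges of $\gamma$. So \eqref{two} and Proposition \ref{stab} give
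$$\|f^{K+1}_x\|_1\le3R+16\cdot405AR+E(K+1)\le c\,\|f^0_x\|_1 .$$
By Lemma \ref{av}, the measures $\mu_x=\big[\sum_{j<K}f^j_x\big]$ satisfy the first two assertions.

Suppose that $x\in U_\Th$, $x'\in U_{\Th'}$ and $d(x,x')\le k$. The cells $\Th,\Th'$ are large for geodesics $\gamma,\gamma'$ going to $o$ from $B(x,R)$ and $B(x',R)$ respectively. Put $g=\min(g(\Th),g(\Th'))$. If $g$ is large enough, $\Th'$ is not contained in a ball of radius $r(k+2R)$, so it is visible for $\gamma$ by Proposition \ref{stab}. Both cells pass within $k+3R$ of the origin of $\gamma$. By Lemma \ref{entry} they share at least $g/8-202A(k+3R)$ edges of $\gamma$. For large $g$, \eqref{piece} forces $\Th=\Th'$.
\end{proof}

In the following statement it is essential that $L$ does not depend on $k$.

\begin{prp}\label{dec}
For every $\eps\in(0,1)$ there is $L$ such that for every $k\ge1$ there is $R'$ with the following property. For every finitely supported measure $\nu$ on $\Ga$ of mass at most $1$, there are finite sets $G_1,\dots,G_p\subseteq\Ga$ at mutual distances greater than $k$, and measures $\eta_x\in\Prob(B(x,R'))$, $x\in\Ga$, such that:
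\begin{itemize}
\item $\|\eta_x-\eta_{xs}\|_1\le\eps$ for all $s\in S$ and $x\in\supp\nu\setminus\bigcup_cG_c$;
\item $\sum_c\|1_{G_c}\sqrt\nu\|_4^2\le L$.
\end{itemize}
\end{prp}

\begin{proof}
Apply Lemma \ref{rel} with $\eps/2$, choosing $o$ at distance greater than $R+1$ from $\supp\nu$. Let $L_0,R_0$ be given by Lemma \ref{cell} for $\eps/2$ and $t=4R+2$, and let $g_*$ correspond to $k$.

For each cell $\Th$ with $g(\Th)\ge g_*$, choose a nearest point map $p_\Th:\Ga\to\Th$, and let $\nu_\Th$ be the image under $p_\Th$ of the restriction of $\nu$ to $U_\Th$. Lemma \ref{cell}, applied to $\nu_\Th$, gives a set $G'_\Th$ and a family of measures indexed by $\Th$. For $x\in\Ga$, let $\eta^\Th_x$ be the member of this family at $p_\Th(x)$. For any other marker $m$, let $\eta^m_x$ be the uniform probability on the vertices of $m$. Put
$$\eta_x=\sum_m\mu_x(m)\,\eta^m_x,\qquad G_\Th=\supp\nu\cap U_\Th\cap p_\Th^{-1}(G'_\Th),$$
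and $\eta_x=\delta_x$ where $\mu_x$ is not defined. We take for the $G_c$ the non-empty sets $G_\Th$, and $R'=2R+R_0+Ag_*$.

Let $x\in\supp\nu\setminus\bigcup_cG_c$ and $s\in S$. If $x\in U_\Th$ with $g(\Th)\ge g_*$, then $p_\Th(x)\notin G'_\Th$ and $d(p_\Th(x),p_\Th(xs))\le t$. So $\|\eta^m_x-\eta^m_{xs}\|_1\le\eps/2$ for every $m$ in the support of $\mu_x$. Since $\|\mu_x-\mu_{xs}\|_1\le\eps/2$, the first assertion follows.

The function $1_{G_\Th}\sqrt\nu$ is bounded by the sum of the right translates of $1_{G'_\Th}\sqrt{\nu_\Th}$ by the elements of $B(1,2R)$. Hence $\|1_{G_\Th}\sqrt\nu\|_4^2\le|B(1,2R)|^2L_0\,\nu(U_\Th)$. The sets $U_\Th$ involved are disjoint, so the second assertion holds with $L=|B(1,2R)|^2L_0$.
\end{proof}

\section{Solidity}\label{s7}

We now turn Proposition \ref{dec} into a splitting of representations. On one summand the group acts normally because of the $L^4$ bound. On the other it acts inside an injective von Neumann algebra.

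\medskip

Throughout the section $(\rho_u\xi)(x)=\xi(xu)$, $M=\rho(\Ga)''$, $\tau$ is the canonical trace of $M$, and $\omega$ is a free ultrafilter on $\mathbb N$. Here is Theorem C:

\begin{thm}\label{LR}
Let $\sigma$ be a normal representation of $M$ on a Hilbert space $\KK$, and let $\pi$ be a commuting representation of a unital $C^*$-algebra $D$. If $a\otimes b\mapsto\sigma(a)\pi(b)$ is min-continuous on $C^*_\rho\odot D$, it is min-continuous on $M\odot D$.
\end{thm}

\begin{proof}
We may assume that $D$ is separable. Fix a unit vector $v\in\KK$. It suffices to show that $\theta(a\otimes b)=\langle\sigma(a)\pi(b)v,v\rangle$ extends from $M\odot D$ to a state of $M\tmin D$.

Represent $D$ faithfully, with infinite multiplicity, on a Hilbert space $H$. The vector states of $C^*_\rho\tmin D$ on $\ell^2(\Ga;H)$ form a convex set which is weak$^*$ dense in the state space. So there are finitely supported unit vectors $\xi_i$, $i\in\mathbb N$, whose states converge to $\theta$ on $C^*_\rho\tmin D$. Let $\HH$ be the Hilbert space ultrapower of $\ell^2(\Ga;H)$ along $\omega$, and let $\xi=(\xi_i)\in\HH$. The bounded sequences in $\ell^\infty\Ga$ act on $\HH$ by multiplication. They form an abelian $*$-algebra $\A$, which is normalized by $\rho(\Ga)$ and commutes with $D$.

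For $\zeta\in\ell^2(\Ga;H)$, write $|\zeta|$ for the function $x\mapsto\|\zeta(x)\|$. Call a vector of $\HH$ \emph{thin} if it has a representative $(\zeta_i)$ with decompositions $\zeta_i=\sum_c\zeta_{i,c}$ into finitely many finitely supported vectors such that:
\begin{itemize}
\item the supports of the $\zeta_{i,c}$ are at mutual distances at least $k_i$, where $\lim_\omega k_i=\infty$;
\item $\sup_i\sum_c\big\||\zeta_{i,c}|\big\|_4^2<\infty$.
\end{itemize}
The set of thin vectors is invariant under $\rho(\Ga)$, $D$ and $\A$. So are its closed linear span $\HH_0$ and the orthogonal complement $\HH_1$. Write $\xi=\xi^{(0)}+\xi^{(1)}$ accordingly.

Say that a vector of $\HH$ is \emph{good} if its functional on $C^*_\rho\odot D$ extends to a positive functional on $M\tmin D$ which is normal in the first variable. We will show that $\xi^{(0)}$ and $\xi^{(1)}$ are good. The sum of the two extensions then agrees with $\theta$ on $C^*_\rho\odot D$, hence on $M\odot D$ by normality, and this proves the theorem.

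\medskip

\emph{Step 1: every vector of $\HH_0$ is good.} Let $\zeta$ be thin. The formula
$$\psi(z)=\lim_\omega\sum_c\langle z\zeta_{i,c},\zeta_{i,c}\rangle$$
defines a positive functional on $M\tmin D$. Since $k_i\to\infty$ along $\omega$, we have $\psi(\rho_u\otimes b)=\langle(\rho_u\otimes b)\zeta,\zeta\rangle$ for all $u\in\Ga$ and $b\in D$. If $a\in M$ has Fourier coefficients $a(u)$, then by \eqref{L4}
$$|\langle(a\otimes1)\zeta_{i,c},\zeta_{i,c}\rangle|\le\sum_u|a(u)|\sum_x|\zeta_{i,c}|(x)\,|\zeta_{i,c}|(xu)\le\|a\|_2\,\big\||\zeta_{i,c}|\big\|_4^2 .$$
So $a\mapsto\psi(a\otimes1)$ is bounded for the $L^2$ norm, and is therefore normal. For $a\ge0$ we have $\psi(a_0^*aa_0\otimes b^*b)\le\|b\|^2\psi(a_0^*aa_0\otimes1)$. It follows that the GNS representation of $\psi$ is normal on $M$.

By normality, every subspace of this GNS space which is invariant under $C^*_\rho\odot D$ is invariant under $M\odot D$. In particular, its restriction to $C^*_\rho\odot D$ is the cyclic representation generated by $\zeta$. Now $\HH_0$ is the closed span of such cyclic subspaces, so as a representation of $C^*_\rho\odot D$ it embeds into their direct sum. Hence all its vectors are good.

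\medskip

\emph{Step 2: the von Neumann algebra $N$ generated on $\HH_1$ by $\A$ and $\rho(\Ga)$ is injective.} Fix $\eps\in(0,1)$ and vectors $\chi^1,\dots,\chi^m\in\HH_1$ with $\sum_j\|\chi^j\|^2<1$. Choose finitely supported representatives such that the measures $\nu_i=\sum_j|\chi^j_i|^2$ have mass at most $1$. For all $i$ and $k$, Proposition \ref{dec} applied to $\nu_i$ gives measures $\eta^{i,k}_x$ and sets whose union we denote by $G^{i,k}$.

We claim that $\lim_\omega\nu_i(G^{i,k})\le\eps$ for some $k$. Suppose not. Let $k_i$ be the largest $k\le i$ with $\nu_i(G^{i,k})>\eps$, or $1$ if there is none. Then $\lim_\omega k_i=\infty$. Since the constant $L$ does not depend on $k$, the vectors $\zeta^j=(1_{G^{i,k_i}}\chi^j_i)_i$ are thin. But $\sum_j\langle\zeta^j,\chi^j\rangle\ge\eps$, which contradicts $\chi^j\perp\HH_0$.

Fix such a $k$. For $u\in\Ga$, let $\alpha_u\in\A$ be the sequence of functions $x\mapsto\eta^{i,k}_x(xu)$. The $\alpha_u$ are positive, they vanish for $|u|>R'$, and their sum is $1$. For $s\in S$, the element
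$$\beta_s=\sum_u|\rho_s\alpha_u\rho_s^*-\alpha_{su}|$$
is the sequence of functions $x\mapsto\|\eta^{i,k}_{xs}-\eta^{i,k}_x\|_1$. Hence $\sum_j\langle\beta_s\chi^j,\chi^j\rangle\le3\eps$.

Let $\A'$ be the commutant of $\A$ on $\HH_1$. The map $P(T)=\sum_u\alpha_u\,\rho_uT\rho_u^*$ from $\A'$ to itself is unital and completely positive, and it is the identity on $N'$. If $0\le T\le1$, then
$$-\beta_s\le\rho_sP(T)\rho_s^*-P(T)\le\beta_s .$$
After rescaling the vectors, this construction applies to any finite subset of $\HH_1$ and any error. We obtain a net of maps $P$ along which each $\beta_s$ tends weakly to $0$. A point-ultraweak cluster point of this net is a conditional expectation from $\A'$ onto $N'$. By (I1), $N'$ and $N$ are injective.

\medskip

\emph{Step 3: $\xi^{(1)}$ is good.} Let $e$ be the projection onto the cyclic subspace of $\xi^{(1)}$ for $C^*_\rho\odot D$. The functional of $\xi^{(1)}$ is dominated by $\theta$, so this cyclic representation embeds into $\KK$. Hence the representation of $C^*_\rho$ on $e\HH_1$ extends to a normal representation of $M$.

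Let $N_0\subseteq N$ be the von Neumann algebra generated by $\rho(\Ga)$, and let $z\in N_0$ be the central support of $e\in N_0'$. Since $N_0z\cong N_0e$, there is a normal $*$-homomorphism $\tilde\sigma:M\to N_0z\subseteq N$ with $\tilde\sigma(\rho_u)=\rho_uz$. The algebra $D$ acts inside $N'$. By Step 2 and (I2), the positive functional $a\otimes b\mapsto\langle\tilde\sigma(a)b\,\xi^{(1)},\xi^{(1)}\rangle$ is min-continuous. As $z\xi^{(1)}=\xi^{(1)}$, it is the required extension.
\end{proof}

Theorem D follows:

\begin{thm}\label{solid}
The $M$-bimodule $\KK=L^2(M^\omega)\ominus L^2(M)$ is weakly contained in the coarse bimodule, and $M$ is a solid $\mathrm{II}_1$ factor.
\end{thm}

\begin{proof}
Identify $L^2(M)$ with $\ell^2\Ga$, so that $M^{\mathrm{op}}$ becomes $M'=\lambda(\Ga)''$. Both $M$ and $M'$ act normally on $\KK$. The vectors of $\KK$ are represented by sequences in $\ell^2\Ga$ which tend weakly to $0$ along $\omega$, and compact operators annihilate them. By Proposition \ref{AO}, the representation on $\KK$ is min-continuous on $C^*_\rho\odot C^*_\lambda$.

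Theorem \ref{LR} with $D=C^*_\lambda$ shows that it is min-continuous on $M\odot C^*_\lambda$. The inversion of $\Ga$ identifies the inclusion $C^*_\lambda\subseteq M'$ with $C^*_\rho\subseteq M$. So we can apply Theorem \ref{LR} to the other variable, with $D=M$. We get min-continuity on $M\odot M^{\mathrm{op}}$, which is the first assertion.

Let $B\subseteq M$ be a diffuse von Neumann subalgebra, and put $Q=B'\cap M$. A weakly null sequence of unitaries of $B$ defines a unit vector $w\in\KK$, and $\langle awb,w\rangle=\tau(ab)$ for $a,b\in Q$. By (I3), $Q$ is injective. Thus $M$ is solid.

Finally, let $h\ne1$ be an element of $\Ga$. It has infinite order by (G1), so it generates a diffuse subalgebra, and its centralizer is amenable by solidity. The group $\Ga$ is not amenable, since it is not exact. So this centralizer has infinite index. All non-trivial conjugacy classes are therefore infinite, and $M$ is a $\mathrm{II}_1$ factor.
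\end{proof}

Let us comment on the hypotheses. Sections \ref{s4} and \ref{s5} use only (L2) and the bound on the diameters, so Corollary B holds for every graphical $C'(1/100)$ labelling of the $\Th_n$ by a finite alphabet, including those of \cite{Os}. Property (L1) is used only in Lemma \ref{cell}. We do not know whether it is necessary for solidity, nor whether $M$ is strongly solid.

\end{document}
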